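\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
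\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tX}{\widetilde{\mathcal{X}}}
\newcommand{\tY}{\widetilde{\mathcal{Y}}}
\newcommand{\tW}{\widetilde{\mathcal{W}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\hook}{\mathbin{\lrcorner}}

\begin{document}

\title[Dual Lagrangian fibrations in general]{The dual Lagrangian fibration of hyper-K\"ahler varieties of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim compactified the dual torus fibration of a Lagrangian fibered hyper-K\"ahler manifold of known deformation type. We construct a compactification for every compact hyper-K\"ahler manifold, and more generally for every $\QQ$-factorial primitive symplectic variety, projective or not, whatever its singular fibers. The dual is again a $\QQ$-factorial primitive symplectic variety. It has the same rational period map and the same locally trivial deformation space as the original, and dualizing commutes with small deformations.
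\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry, as proposed in \cite{SYZ}, attaches to a Lagrangian torus fibration a second one with dual fibers. Its holomorphic version concerns a Lagrangian fibration $\pi : X \to B$ of a compact hyper-K\"ahler manifold. The smooth fibers are easy to dualize. The problem is to fill in the remaining ones so that the result is symplectic and has the same moduli as $X$.

Kim \cite{Kim21} made this precise as follows. The smooth part $X_0 \to B_0$ of $\pi$ is a torsor under an abelian scheme $P_0$, which has a canonical primitive polarization $\lambda : P_0 \to \check P_0$. The finite \'etale group scheme $K_0 = \ker \lambda$ is the \emph{polarization scheme}, and
\[ \check X_0 = X_0/K_0 \longrightarrow B_0 \]
is the \emph{dual torus fibration}. For $X$ of $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, OG10 or OG6-type, Kim proved that $K_0$ is a constant group $K$. It lies in the group $\Aut^\circ(X/B)$ of automorphisms over $B$ that are trivial on $H^2(X,\ZZ)$. Hence the orbifold $X/K$ compactifies $\check X_0$ and has the same periods and deformations as $X$. The proof uses explicit members of the four deformation classes, and Kim expected similar results in general.

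We show that a dual with the same periods and deformations always exists. Since the dual of a manifold can be singular, we allow singularities from the start. This gives a class of varieties that is closed under duality. The terminology is fixed in \S\ref{sec:notation}.

\begin{theorem} \label{thm:main}
Let $\pi : X \to B$ be a Lagrangian fibration of a compact hyper-K\"ahler manifold of any deformation type, or more generally of a $\QQ$-factorial primitive symplectic variety. Let $N$ be the degree of $K_0$ over $B_0$. There is a $\QQ$-factorial primitive symplectic variety $\check X$ with a Lagrangian fibration $\check\pi : \check X \to B$ such that:
\begin{enumerate}
\item $\check\pi^{-1}(B_0) = X_0/K_0$. If $X$ is an irreducible symplectic variety, for instance a hyper-K\"ahler manifold, then $\check X$ is an irreducible symplectic variety.
\item For a suitable scaling of the Beauville--Bogomolov form of $\check X$, there is a Hodge isometry
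\[ \psi : H^2(X,\QQ) \xrightarrow{\ \sim\ } H^2(\check X,\QQ) \]
matching the pullbacks of an ample class of $B$. With this scaling, the Fujiki constants satisfy $c_{\check X} = c_X/N$.
\item There is an isomorphism $\Def^{\lt}(X) \cong \Def^{\lt}(\check X)$ under which $\psi$ identifies the period maps. Along the hypersurface where $\pi$ deforms, each deformation $\check X_t$ compactifies the dual torus fibration of $X_t$.
\end{enumerate}
\end{theorem}

Here $X$ need not be projective, $B$ may be singular, and $\pi$ may have multiple fibers. The construction does not require $K_0$ to be constant. The next theorem says when it gives a quotient of $X$. In particular, it returns Kim's orbifold for the known deformation types.

\begin{theorem} \label{thm:quotient}
Let $\pi : X \to B = \PP^n$ be a Lagrangian fibration of a compact hyper-K\"ahler manifold. The following are equivalent.
\begin{enumerate}
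\item The polarization scheme of every small deformation of $\pi$ is constant.
\item $K_0$ is a constant group $K$, acting on $X$ as a subgroup of $\Aut^\circ(X/B)$.
\item The map $X \dashrightarrow \check X$ is a finite morphism.
\end{enumerate}
In this case $\check X = X/K$. These conditions hold, for any deformation type, if the discriminant divisor is irreducible and the fiber over its general point has first Betti number $2n-1$.
\end{theorem}

We do \emph{not} prove that these conditions hold for every hyper-K\"ahler manifold, nor that its dual always has quotient singularities. In the generality of Theorem \ref{thm:main}, the constancy of $K_0$ is false, already for a four-dimensional orbifold (Section \ref{sec:example}). So some construction other than a finite group quotient is necessary.

When there is a section, duality is an involution and satisfies topological mirror symmetry.

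\begin{theorem} \label{thm:section}
In Theorem \ref{thm:main}, assume that $X$ is projective and terminal and that $\pi$ has a rational section. Then $\check X$ is projective and terminal, its dual is birational to $X$ over $B$, and $X$ and $\check X$ have the same stringy $E$-function.
\end{theorem}

\begin{remark}
The closest earlier result for arbitrary deformation types is due to Sacc\`a \cite{Sac24}; see also \cite{LLX24}. For a projective Lagrangian fibration with local sections in codimension one, she uses the minimal model program to construct $\QQ$-factorial terminal symplectic compactifications of torsors under isogenous group schemes. The N\'eron model of $\check P_0$ is constructed in \cite{Kim24} when $X$ is smooth and every fiber has a reduced component. For the dual fibration, these works do not give the comparisons (2) and (3) of Theorem \ref{thm:main}. Explicit dual pairs of orbifolds appear in \cite{MT07, Men14}.

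Engel and Marquand \cite{EM26} have outlined an argument that every hyper-K\"ahler manifold with $b_2 \ge 5$ is of known type, without claiming a complete proof. Granting it, Kim's theorem would apply to all those manifolds. It would not cover $b_2 = 4$ or singular varieties. We use no classification result.
\end{remark}

The proof has two main steps. First, we take the quotient of the whole deformation of $\pi$ at once. We find a model of it whose divisors are exactly the images of the divisors of the original family. As in \cite{Sac24}, the minimal model program enters here, but only through finite generation. Second, we prove that this model is locally trivial over the deformation space. For this we lift vector fields from the deformation space with logarithmic poles, take their traces, and cancel the poles by Hamiltonian vector fields. The comparison of periods then becomes a topological computation.

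\subsection{Structure of the paper}
Section \ref{sec:family} shows that the deformation of $\pi$ is locally projective. Section \ref{sec:model} constructs the model, and Section \ref{sec:lt} proves its local triviality. Theorems \ref{thm:main}, \ref{thm:quotient} and \ref{thm:section} are proved in Sections \ref{sec:dual}, \ref{sec:quotient} and \ref{sec:section}. Section \ref{sec:example} contains an example. Appendix \ref{sec:appendix} states the main results that we quote.

\subsection{Notation and conventions} \label{sec:notation}
A \emph{primitive symplectic variety} is a normal compact K\"ahler variety $X$ with rational singularities and $H^1(X,\cO_X) = 0$, such that $H^0(X_\reg,\Omega^2)$ is spanned by a symplectic form $\sigma$. We write $\dim X = 2n$. It is an \emph{irreducible symplectic variety} if $\sigma$ generates the algebra of reflexive forms on every connected finite quasi-\'etale cover. We call $X$ \emph{$\QQ$-factorial} if, for a resolution $\widetilde X$, the space $H^2(\widetilde X,\QQ)$ is spanned by $H^2(X,\QQ)$ and the exceptional divisors. For projective $X$ this is the usual notion.

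A \emph{Lagrangian fibration} is a surjective morphism $\pi : X \to B$ with connected fibers onto a normal projective variety with $0 < \dim B < 2n$. The open set $B_0 \subset B_\reg$ is the locus over which $\pi$ is smooth. The pullback of a fixed ample class of $B$ is $h$, and $h^\perp \subset H^2(X,\QQ)$ is its orthogonal for the Beauville--Bogomolov form $q_X$.

We use two facts about forms without comment. On a space with rational singularities, reflexive forms extend holomorphically to resolutions \cite{KS21}. Under a proper generically finite map of complex manifolds, the trace of a holomorphic form is holomorphic.

\section{The polarization scheme and line bundles in families} \label{sec:family}

Until the end of Section \ref{sec:dual}, $\pi : X \to B$ is as in Theorem \ref{thm:main}. Let $S \subset \Def^{\lt}(X)$ be the hypersurface where $h$ remains of type $(1,1)$. Theorem \ref{thm:fibration} provides a family of Lagrangian fibrations
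\[ \cX \xrightarrow{\ \pi\ } \cB \longrightarrow S .\]
We take $S$ to be a ball with coordinates $t_1, \dots, t_m$ centered at $X$, and shrink it whenever needed. We identify $H^2(\cX,\ZZ)$ with $H^2(X,\ZZ)$. Fix a simultaneous resolution $\tX \to \cX$ and a relative symplectic form $\sigma = (\sigma_t)_{t \in S}$.

The letter $U$ denotes a sufficiently small Stein neighborhood in $\cB$ of a point of $B$. Since $B$ is compact, we may assume that finitely many of these cover $\cB$. Let $\cB_0$ be the open set where $\cB \to S$ is smooth and over which $\pi$ is smooth. Put $\cX_0 = \pi^{-1}(\cB_0)$ and $\cX_U = \pi^{-1}(U)$.

\subsection{The polarization scheme}
We recall the standard construction. Let $F \subset X_t$ be a fiber over $\cB_0$. Since $F$ is Lagrangian, the image of $H^2(X,\QQ) \to H^2(F,\QQ)$ has type $(1,1)$. By the Fujiki relation, $\int_F x^n$ is a nonzero constant times $q_X(x,h)^n$. So for $x \in h^\perp$ and a K\"ahler class $\omega$ on $X_t$, the number $\int_F (\omega + sx)^n$ does not depend on $s$. The Hodge index theorem gives
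\begin{equation} \label{eq:kernel}
\ker \big( H^2(X,\QQ) \to H^2(F,\QQ) \big) = h^\perp .
\end{equation}
The image is thus spanned by a primitive ample class $\theta$, which is invariant under the monodromy of $\cB_0$.

The bundle $\Omega^1_{\cB_0/S}$ acts on $\cX_0$ through $\sigma$ by fiberwise translations. The stabilizer is a local system $\Lambda$ with fiber $H_1(F,\ZZ)$, whose local sections are closed relative $1$-forms. Let $\Lambda^\vee \subset \Lambda \otimes \QQ$ be the dual lattice with respect to $\theta$. Then
\[ \cK_0 = \Lambda^\vee/\Lambda \]
is the family of polarization schemes. It has degree $N$ and acts freely on $\cX_0$. The local sections of $\Lambda^\vee$ are also closed, so this action preserves $\sigma$.

\subsection{Local projectivity}
A Cartier divisor $D$ on $\cX_U$ \emph{represents} $x \in H^2(X,\ZZ)$ if $c_1(D)$ is the restriction of $x$. We call $D$ \emph{admissible} if it represents some class. The following is a version in families of Campana's local projectivity theorem \cite{Cam21}.

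\begin{proposition} \label{prop:projective}
Every class in $H^2(X,\ZZ)$ is represented by a Cartier divisor on $\cX_U$. There is a class $\alpha$ whose representatives are ample over $U$, for every $U$.
\end{proposition}
\begin{proof}
Let $\cX^j \subset \cX$ be defined by $t_{j+1} = \dots = t_m = 0$. Put $\mathcal F_j = R^2\pi_*\cO_{\cX^j}$, and let $\mathcal T_j \subset \mathcal F_j$ be the coherent subsheaf of sections vanishing over $\cB_0$. We claim that $\mathcal T_j = 0$ near $B$. For $j = 0$, we have $\mathcal F_0 = R^2\pi_*\omega_X$, which is torsion-free by Theorem \ref{thm:takegoshi} applied to a resolution of $X$. For $j > 0$, use the exact sequence
\[ \mathcal F_j \xrightarrow{\ t_j\ } \mathcal F_j \longrightarrow \mathcal F_{j-1} .\]
By induction, a germ $s$ of $\mathcal T_j$ at a point of $B$ equals $t_j s'$ for some $s'$. Over $\cB_0$ the map $\pi$ is a smooth family of tori, so multiplication by $t_j$ on $\mathcal F_j$ is injective there. Hence $s' \in \mathcal T_j$, and Nakayama's lemma proves the claim.

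A class $x \in H^2(X,\ZZ)$ defines a section of $R^2\pi_*\cO_\cX$. Its value at a point of $\cB_0$ is the $(0,2)$-part of $x|_F$, which is zero. So the section vanishes. By the exponential sequence, $x|_{\cX_U}$ is the first Chern class of a line bundle.

Take a rational class close to a K\"ahler class of $X$, and let $\alpha$ be a positive multiple that lifts to $H^2(X,\ZZ)$. Its $(1,1)$-part $\omega$ is K\"ahler. Let $L$ be a line bundle on $\cX_U$ with class $\alpha$, and let $V$ be a K\"ahler resolution of a subvariety of a fiber $X_b$, with $b \in B \cap U$. By the previous paragraph, the image of $H^2(X,\QQ) \to H^2(V,\QQ)$ has type $(1,1)$. So $c_1(L|_V)$ is the pullback of $\omega$, and $L|_V$ is nef and big. Therefore $X_b$ is Moishezon, and $L|_{X_b}$ is ample by the Nakai--Moishezon criterion. Thus $L$ is relatively ample near $b$. Finally, $\cX_U$ is now projective over a Stein space, so its line bundles come from Cartier divisors.
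\end{proof}

\section{A model of the quotient} \label{sec:model}

The aim of this section is Proposition \ref{prop:model}, which extends $\cX_0/\cK_0$ over $\cB$. To state it, we need a first extension and some terminology.

\subsection{The space of orbits}
Sending a point to its $\cK_0$-orbit defines a map $\cX_0 \to \Sym^N \cX$. This map is meromorphic on $\cX$. Indeed, by Proposition \ref{prop:projective}, near a fiber $X_b$ the space $\cX$ comes from a projective scheme over $\cO_{\cB,b}$. The generic fiber of this scheme is a torsor under a polarized abelian variety, and on it the orbit map is an algebraic morphism.

Let $\cZ$ be the normalization of the closure of the image. It is proper over $\cB$ and equals $\cX_0/\cK_0$ over $\cB_0$. The normalized graph $\cW$ has projections
\[ \cX \xleftarrow{\ p\ } \cW \xrightarrow{\ r\ } \cZ .\]
The map $p$ is bimeromorphic. The map $r$ is finite of degree $N$, because a point of the graph is a $0$-cycle together with a point of its support.

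If $D$ is a Cartier divisor on $\cX_U$, then $r_*p^*D$ is locally defined by a norm, so it is Cartier. Its line bundle is pulled back from the one on $\Sym^N \cX_U$ induced by $\cO(D)^{\boxtimes N}$. In particular, it is ample over $U$ when $D$ is.

\begin{definition}
A \emph{model} is a normal complex space, proper over $\cB$ and bimeromorphic to $\cZ$ over $\cB$. We also use the word over $U$. A prime divisor on a model is \emph{good} if it is the strict transform of $r(p^{-1}_*G)$ for a prime divisor $G \subset \cX$, and \emph{bad} otherwise. The \emph{transform} $\check D$ of a Cartier divisor $D$ on $\cX_U$ is obtained by pulling $r_*p^*D$ back to a common resolution and pushing it forward to the model.
\end{definition}

We keep the letters $p$ and $r$ for the maps from any modification of $\cW$ that dominates a given model. The formula $\check D = r_*p^*D$ then holds on that model.

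Put $dt = dt_1 \wedge \dots \wedge dt_m$ and $\Omega = \sigma^n \wedge dt$. The form $\Omega$ generates the canonical sheaf of $\cX$ and is holomorphic on every resolution. The forms $\sigma$ and $\Omega$ descend to forms $\check\sigma$ and $\check\Omega$ on $\cX_0/\cK_0$.

\begin{lemma} \label{lem:good}
The form $\check\Omega$ is holomorphic on every smooth model and does not vanish along good divisors. If all prime divisors of a model $\cY$ are good, then:
\begin{enumerate}
\item $\check\Omega$ generates the canonical sheaf of $\cY$, and $\cY$ has canonical, hence rational, singularities;
\item if $c_1(D) = 0$, then $\check D$ is Cartier on $\cY_U$ with $c_1(\check D) = 0$, and the transform of $D$ on a resolution is its pullback.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $\check\Omega = \frac1N \Tr \Omega$ is holomorphic on smooth models. If it vanished along a good divisor, its pullback $\Omega$ would vanish along a divisor of $\cX$. This proves the first sentence and (1).

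For (2), let $\tY$ be a resolution. The transform of $D$ on $\tY_U$ has class $r_*p^*c_1(D) = 0$. Its line bundle is therefore the exponential of an element of $H^1(\tY_U,\cO) = H^1(\cY_U,\cO)$. So it descends to a topologically trivial line bundle on $\cY_U$.
\end{proof}

\subsection{Contracting the bad divisors}

\begin{proposition} \label{prop:model}
There is a model $\cY \to \cB$, equal to $\cX_0/\cK_0$ over $\cB_0$, such that:
\begin{enumerate}
\item the prime divisors of $\cY$ are exactly the good ones;
\item $\check D$ is $\QQ$-Cartier for every admissible divisor $D$;
\item there is a class $\alpha' \in H^2(X,\ZZ)$ whose representatives have relatively ample transforms.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a projective resolution $\cV \to \cZ$ that is an isomorphism over $\cB_0$, with structure map $\rho : \cV \to \cB$. The bad divisors of $\cV$ lie over $\cB \setminus \cB_0$, so they are finite in number. Let $E$ be their sum.

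\emph{Step 1: finite generation.} Let $A$ be an effective divisor on $\cX_U$ representing the class $\alpha$ of Proposition \ref{prop:projective}. Let $\cR_k$ be the sheaf on $U$ of meromorphic functions $f$ on $\cV$ such that $\divi f + k\check A \ge 0$ outside $E$. Put $\cR = \bigoplus_{k \ge 0} \cR_k$.

Choose a Cartier divisor $A' \ge p_*r^*\check A$ on $\cX_U$. Every prime divisor of $\cX$ lies over a good divisor. So $f \in \cR_k$, viewed as a function on $\cX$, satisfies $\divi f + kA' \ge 0$. Since $A'$ is Cartier, the inequality persists on every modification of $\cX$. Each component of $E$ lies under a divisor of such a modification. Hence there is an integer $c > 0$, independent of $f$ and $k$, such that $f$ has poles of order at most $kc$ along $E$. This gives
\begin{equation} \label{eq:ring}
\cR_k = \rho_*\cO\big(k(\check A + E')\big) \quad \text{for every divisor } E' \ge cE \text{ supported on } E .
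\end{equation}

By Lemma \ref{lem:good}, $K_\cV = \divi \check\Omega$ is effective and supported on $E$. For $l \gg 0$, the pair $(\cV_U, \Gamma)$ with $\Gamma = \frac1l(\check A + cE)$ is klt, and
\[ l(K_\cV + \Gamma) = \check A + cE + lK_\cV .\]
By \eqref{eq:ring} and Theorem \ref{thm:fg}(1), $\cR$ is locally finitely generated.

\emph{Step 2: the ample model.} Put $\cY'_U = \Proj \cR$. It is the ample model of the relatively big divisor $\check A + (c+1)E$. Thus $\cV_U \dashrightarrow \cY'_U$ is bimeromorphic, extracts no divisor, and contracts the stable fixed part of this divisor. By \eqref{eq:ring}, the fixed part contains $E$. On the other hand, $\cR$ contains the section algebra of the ample divisor $\check A$ on $\cZ_U$. So no good divisor is contracted, and nothing changes over $\cB_0$. Therefore $\cY'_U$ satisfies (1), and $\check A$ is $\QQ$-Cartier and relatively ample on it.

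If $A_1$ is another representative of $\alpha$, then $\check A_1$ is also relatively ample on $\cY'_U$, by Lemma \ref{lem:good}(2). The models obtained from $A$ and $A_1$ are isomorphic in codimension one and share a relatively ample divisor, so they coincide. Hence the $\cY'_U$ glue to a model satisfying (1) and (3).

\emph{Step 3: small modifications.} Let $x_1, \dots, x_\nu$ generate $H^2(X,\ZZ)$, with local representatives $D_1, \dots, D_\nu$. For $j = 1, \dots, \nu$ in turn, replace the current model by
\[ \Proj \bigoplus_{k \ge 0} \cO(k\check D_j) .\]
This exists by Theorem \ref{thm:fg}(2). It is independent of the representative $D_j$ by Lemma \ref{lem:good}(2), so it is defined globally. It is a small modification, and an isomorphism over the smooth locus. On it, $\check D_j$ is $\QQ$-Cartier and ample over the previous model. Property (1) is preserved, as is the $\QQ$-Cartier property of the earlier $\check D_i$. Property (3) is preserved on replacing $\alpha'$ by $k\alpha' + x_j$ with $k \gg 0$.

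At the end, all $\check D_j$ are $\QQ$-Cartier. An admissible divisor differs from a combination of the $D_j$ by a divisor with $c_1 = 0$, so (2) follows from Lemma \ref{lem:good}(2).
\end{proof}

\section{Local triviality of the dual family} \label{sec:lt}

So far we know nothing about the individual fibers of $\cY \to S$. The main result of this section controls all of them.

\begin{proposition} \label{prop:lt}
The family $\cY \to S$ is locally trivial.
\end{proposition}

The map $\cX \dashrightarrow \cY$ need not be a morphism, so local trivializations of $\cX$ cannot be pushed down. We replace them by one meromorphic vector field on all of $\cX_U$. Put $\Psi = n\,\sigma^{n-1} \wedge dt$. It is a $\cK_0$-invariant holomorphic form on $\tX$. For a relative $1$-form $\gamma$, let $\gamma^\sharp$ be the meromorphic vector field tangent to the fibers over $S$ with $\gamma^\sharp \hook \sigma = \gamma$. Then
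\begin{equation} \label{eq:sharp}
\gamma^\sharp \hook \Omega = \gamma \wedge \Psi .
\end{equation}

\begin{lemma} \label{lem:field}
Fix $i$. There are admissible divisors $D_0, \dots, D_\nu$ on $\cX_U$, functions $a_j \in \cO(S)$, and a meromorphic vector field $\xi$ on $\tX_U$ lifting $\partial/\partial t_i$, with the following property. If $s_j$ are local equations of the pullbacks of the $D_j$ near a point of $\tX_U$, then
\[ \xi \hook \Omega + \sum_j a_j \, d\log s_j \wedge \Psi \]
is holomorphic near that point.
\end{lemma}
\begin{proof}
Choose holomorphic lifts $v_u$ of $\partial/\partial t_i$ on the members of an open cover of $\tX$, indexed by $u$. By Griffiths' formula, the Gauss--Manin derivative $\nabla_i[\sigma]$ comes from an element of $\mathbb H^2(\tX,\Omega^{\ge 1}_{\tX/S})$ whose image in $H^1(\tX,\Omega^1_{\tX/S})$ is, up to sign, the class of the cocycle
\[ \eta_{uu'} = (v_u - v_{u'}) \hook \sigma .\]

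The periods lie in $H^2(X,\CC)$, so $\nabla_i[\sigma] = \sum_{j=1}^\nu a_jx_j$ with $a_j \in \cO(S)$. Let $D_j$ represent $x_j$. Over $U$, the class $\sum a_jc_1(D_j)$ is a second lift of $\nabla_i[\sigma]$ in the exact sequence
\[ H^1(\tX_U,\cO) \xrightarrow{\ d\ } \mathbb H^2(\tX_U,\Omega^{\ge 1}_{\tX/S}) \longrightarrow \mathbb H^2(\tX_U,\Omega^{\bullet}_{\tX/S}) .\]
The two lifts differ by $d\beta$ for some $\beta \in H^1(\tX_U,\cO) = H^1(\cX_U,\cO)$. Let $D_0$ be a divisor of the line bundle $\exp\beta$. It represents the zero class, and its Chern class in $H^1(\tX_U,\Omega^1_{\tX/S})$ is $d\beta$ up to a nonzero constant.

After absorbing constants into the $a_j$ and refining the cover, we obtain
\[ \eta_{uu'} = \sum_{j=0}^\nu a_j \,(d\log s_{j,u} - d\log s_{j,u'}) + \gamma_u - \gamma_{u'} .\]
Here $s_{j,u}$ is a local equation of $D_j$, and the $\gamma_u$ are holomorphic relative $1$-forms. So the vector fields
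\[ v_u - \Big( \gamma_u + \sum_j a_j \, d\log s_{j,u} \Big)^\sharp \]
agree on overlaps and define $\xi$. The stated property follows from \eqref{eq:sharp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lt}]
Fix $i$ and $y \in \cY_U$, and take $\xi$ from Lemma \ref{lem:field}. Let $\tW$ be a resolution of $\cW$ that dominates $\tX$ and $\cY$. Define a meromorphic vector field $\check\xi$ on $\cY_U$ by
\[ \check\xi \hook \check\Omega = \tfrac1N \Tr (\xi \hook \Omega) .\]
Over $\cB_0$ it is the average of $\xi$, so it lifts $\partial/\partial t_i$. By Proposition \ref{prop:model}(2), there is $k > 0$ such that each $k\check D_j$ has an equation $\check s_j$ near $y$. Put
\[ \zeta = \check\xi + \frac1{kN} \sum_j a_j \,(d\log \check s_j)^\sharp ,\]
where $\sharp$ now refers to $\check\sigma$. This is another meromorphic lift of $\partial/\partial t_i$.

We claim that $\zeta$ is holomorphic near $y$. Outside a subset of codimension two, $\cY$ is smooth and $r : \tW \to \cY$ is finite. Take a small neighborhood of a point of this locus. Its preimage is a disjoint union of small open sets, so there each $p^*D_j$ has an equation $s_j$. Taking the trace of the form in Lemma \ref{lem:field} shows that
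\[ \check\xi \hook \check\Omega + \frac1N \sum_j a_j \, d\log \Nm(s_j) \wedge \check\Psi \]
is holomorphic. Here $\check\Psi = \frac1N\Tr\Psi$ is holomorphic as well. The function $\Nm(s_j)$ is an equation of $\check D_j$, so $\Nm(s_j)^k/\check s_j$ is a unit. Hence $\zeta \hook \check\Omega$ is holomorphic. Since $\check\Omega$ has no zeros, $\zeta$ is holomorphic outside codimension two. The claim follows because $\cY$ is normal.

Thus every $\partial/\partial t_i$ lifts to a holomorphic vector field near $y$. Their flows identify a neighborhood of $y$ with a product over $S$; see \cite[Ch.~2]{Fis76}.
\end{proof}

Fix a simultaneous resolution $\mu : \tY \to \cY$. We write $Y_t$ and $\widetilde Y_t$ for the fibers over $t$, and $Y$ for the central fiber of $\cY$.

\begin{corollary} \label{cor:fibers}
Each $Y_t$ is a normal compact variety with rational singularities that compactifies the dual torus fibration of $X_t$. It is bimeromorphic to a K\"ahler manifold, and $H^1(Y_t,\cO) = 0$. The form $\check\sigma$ is a holomorphic relative form on $\tY$. Its restriction $\check\sigma_t$ spans $H^0(\widetilde Y_t,\Omega^2)$ and is symplectic on the smooth locus of $Y_t$.
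\end{corollary}
\begin{proof}
By local triviality, $Y_t$ is normal with rational singularities. It is connected because $\cY$ is connected and topologically trivial over $S$. So it is irreducible, and its part over $\cB_0$ is dense.

The form $\check\sigma \wedge dt = \frac1N\Tr(\sigma \wedge dt)$ is holomorphic on $\tY$, hence so is the relative form $\check\sigma$. It is nondegenerate on $\cY_\reg$ because $\check\sigma^n \wedge dt = \check\Omega$ has no zeros there. Finally, $X_t \dashrightarrow Y_t$ is dominant. So $\widetilde Y_t$ lies in Fujiki's class $\mathcal C$ and satisfies Hodge symmetry, and its holomorphic forms inject into those of a resolution of $X_t$.
\end{proof}

\section{The dual Lagrangian fibration of a primitive symplectic variety} \label{sec:dual}

In this section we prove Theorem \ref{thm:main} with $\check X = Y$. We first compute $H^2(Y,\QQ)$ and then construct a K\"ahler form. Choose a resolution $\tW$ of $\cW$, isomorphic to $\cX_0$ over $\cB_0$, with maps $p : \tW \to \tX$ and $r : \tW \to \tY$. Let $S^\circ \subset S$ be the connected dense open set over which $\tW \to S$ is smooth, and write $W_t$ for its fibers.

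\subsection{The second cohomology}

\begin{proposition} \label{prop:cohomology}
The variety $Y$ is $\QQ$-factorial, and there is an isomorphism $\iota : H^2(X,\QQ) \to H^2(Y,\QQ)$ such that:
\begin{enumerate}
\item if $D$ represents $x$, then $\iota(x)$ restricts to $\frac1N c_1(\check D)$ on $\cY_U$;
\item $\iota[\sigma_t] = [\check\sigma_t]$ for all $t \in S$;
\item $\int_Y \iota(x)^{2n} = \frac1N \int_X x^{2n}$ for all $x \in h^\perp$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Construction.} Let $D$ represent $x$. On $\tY_U$ we can write $\frac1N r_*p^*D = \frac1N\mu^*\check D + E_x$, where $E_x$ is a $\mu$-exceptional $\QQ$-divisor. By Lemma \ref{lem:good}(2), $E_x$ is independent of $D$. So it is defined globally and is linear in $x$. Since $\cY$ has rational singularities, $R^1\mu_*\QQ = 0$, and the sequence
\[ 0 \to H^2(\cY,\QQ) \to H^2(\tY,\QQ) \to H^0(\cY,R^2\mu_*\QQ) \]
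is exact. The same holds over $U$. Hence there is a unique class $\iota(x) \in H^2(\cY,\QQ) = H^2(Y,\QQ)$ with
\[ \tfrac1N r_*p^*x = \mu^*\iota(x) + [E_x] ,\]
and it satisfies (1).

\emph{Periods.} Let $t \in S^\circ$ and $x = [\sigma_t]$. On $W_t$ we have $p^*\sigma_t = r^*\check\sigma_t$, so $\frac1N r_*p^*x = [\check\sigma_t]$. This class has degree zero on all curves of $\widetilde Y_t$. The negativity lemma gives $E_x = 0$. This proves (2) on $S^\circ$, and by continuity on $S$.

Now consider the condition
\begin{equation} \label{eq:pullback}
r^*\mu^*\iota(x) = p^*x \quad \text{in } H^2(W_t) .
\end{equation}
It defines a rational subspace of $H^2(X,\CC)$ that does not depend on $t \in S^\circ$. This subspace contains $[\sigma_t]$ and $[\bar\sigma_t]$ for all $t \in S^\circ$. By local Torelli, the periods and their first derivatives at $t$ span $\{\sigma_t, h\}^\perp$. This is a hyperplane in $h^\perp \otimes \CC$ not containing $\bar\sigma_t$. So \eqref{eq:pullback} holds for all $x \in h^\perp$, which gives (3).

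\emph{Injectivity.} Translations act trivially on the cohomology of a smooth fiber $F$. So the restriction of $\iota(x)$ to the dual fiber pulls back to $x|_F$. If $\iota(x) = 0$, then $x \in h^\perp$ by \eqref{eq:kernel}, and $x = 0$ by \eqref{eq:pullback}.

\emph{Surjectivity.} Let $\mathcal E \subset H^2(\tY,\QQ)$ be spanned by the $\mu$-exceptional divisors. Let $\mathcal E' \subset H^2(\tW,\QQ)$ be spanned by the divisors that are exceptional over $\cX$. Since $X$ is $\QQ$-factorial, $\mathcal E'$ has codimension $b_2(X)$. We claim that
\[ r^*u \in \mathcal E' \ \Longrightarrow \ u \in \mathcal E .\]
Write $r^*u = [G]$, with $G$ a $\QQ$-divisor exceptional over $\cX$. Then $V = \frac1N r_*G$ has class $u$, and both $G$ and $V$ lie over $\cB \setminus \cB_0$. The divisor $r^*V - G$ has trivial class, and $H^1(\tW,\cO) = H^1(\cX,\cO) = 0$. So $k(r^*V - G) = \divi f$ for some $k > 0$ and some meromorphic function $f$. This function is holomorphic on $\cX_0$, hence constant on the fibers of $\cX_0 \to \cB_0$, so it descends to $\tY$. Replacing $V$ by $V - \frac1k\divi f$, we get $r^*V = G$. A good divisor lies under a divisor that is not exceptional over $\cX$, so it cannot occur in $V$. By Proposition \ref{prop:model}(1), $V$ is $\mu$-exceptional. This proves the claim.

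Thus $\mathcal E$ has codimension at most $b_2(X)$. It meets $H^2(Y,\QQ)$ trivially by the negativity lemma, and $b_2(Y) \ge b_2(X)$ since $\iota$ is injective. Therefore $\iota$ is bijective and $H^2(\tY,\QQ) = H^2(Y,\QQ) \oplus \mathcal E$.
\end{proof}

\subsection{The K\"ahler property}

\begin{proposition} \label{prop:kahler}
The variety $Y$ is K\"ahler.
\end{proposition}
\begin{proof}
Write $\check\pi : Y \to B$ for the projection, and let $\sigma$ denote the class of the symplectic form of $X$. By Corollary \ref{cor:fibers}, $H^2(Y,\cO)$ is spanned by the image of $\iota(\bar\sigma)$. So for some $c \in \CC$ the real class
\[ a = \iota(\alpha' + c\sigma + \bar c\bar\sigma) \]
maps to zero in $H^2(Y,\cO)$. Let $\mathcal{PH} = \cO/\RR$ be the sheaf of real pluriharmonic functions. Then $a$ lifts to $H^1(Y,\mathcal{PH})$. Represent a lift by a smooth $(1,1)$-form $\eta$ with local potentials.

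Fix $b \in B$. The classes $a$ and $\iota(\alpha')$ have the same degree on every curve. So $a$ is an ample real class on the projective scheme $\check\pi^{-1}(b)$. Write $a$ as a positive combination of nearby rational classes. By Proposition \ref{prop:cohomology}(1), over a neighborhood $O$ of $b$ we get $a = \sum e_k\, c_1(M_k)$, with $e_k > 0$ and relatively ample line bundles $M_k$ on $Y_O$.

The classes of $\eta$ and $\sum e_kM_k$ in $H^1(Y_O,\mathcal{PH})$ differ by the image of an element of $H^1(Y_O,\cO)$. We remove the difference by twisting $M_1$ with a topologically trivial line bundle, which does not affect relative ampleness. After shrinking $O$, each $M_k$ has a metric of positive curvature. Hence $\eta + i\partial\bar\partial\varphi_O$ is K\"ahler on $Y_O$ for some smooth function $\varphi_O$.

Take a finite cover of $B$ by such sets, a subordinate partition of unity $\chi_O$, and a K\"ahler form $\omega_B$. Consider
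\[ \eta + i\partial\bar\partial \sum_O (\chi_O \circ \check\pi)\,\varphi_O + C\,\check\pi^*\omega_B .\]
The sum of the first two terms has local potentials that are convex combinations of strictly plurisubharmonic functions, with coefficients pulled back from $B$. So it is positive in the directions killed by $d\check\pi$. By compactness, the whole form is K\"ahler for $C \gg 0$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\check X = Y$. By Corollary \ref{cor:fibers} and Propositions \ref{prop:cohomology} and \ref{prop:kahler}, it is a $\QQ$-factorial primitive symplectic variety with $\check\pi^{-1}(B_0) = X_0/K_0$. Since $B$ is normal, $\check\pi$ has connected fibers, so it is a Lagrangian fibration.

(1) Assume that $X$ is irreducible symplectic, and let $Y' \to Y$ be a connected finite quasi-\'etale cover. It is \'etale over $Y_\reg$. Since $\cY_\reg \to S$ is topologically trivial, it extends to an \'etale cover of $\cY_\reg$. By Proposition \ref{prop:model}(1), the map $\cX \dashrightarrow \cY$ contracts no divisor. So outside a subset of codimension two it is a morphism from $\cX_\reg$ to $\cY_\reg$. Pull the cover back, extend it to $\cX_\reg$, and restrict it to $X_\reg$. A connected component gives a quasi-\'etale cover $X' \to X$ with a dominant meromorphic map $X' \dashrightarrow Y'$. The reflexive forms of $Y'$ inject into those of $X'$, so they are generated by $\check\sigma$.

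(2) By Proposition \ref{prop:cohomology}(3) and the Fujiki relations, the quadratic forms $q_Y \circ \iota$ and $q_X$ are proportional on $h^\perp$. Evaluating on $\sigma + \bar\sigma$ shows that the factor is positive. Scale $q_Y$ so that it is $1$. Then $c_Y = c_X/N$. The class $\check h = \iota(h)$ is the pullback of the chosen ample class of $B$.

Choose an isotropic rational class $e$ with $q_X(e,h) = 1$, and put $T = \{e,h\}^\perp$, so that $h^\perp = T \oplus \QQ h$. The orthogonal of $\iota(T)$ is a nondegenerate plane containing the isotropic vector $\check h$. It therefore contains an isotropic vector $\check e$ with $q_Y(\check e,\check h) = 1$. Define
\[ \psi|_{h^\perp} = \iota|_{h^\perp}, \qquad \psi(e) = \check e .\]
This is an isometry. It sends $\sigma$ to $\check\sigma$, so it is a Hodge isometry.

(3) The isometry $\psi$ identifies the two period domains. By local Torelli, it induces an isomorphism $\Def^{\lt}(X) \cong \Def^{\lt}(Y)$. By Proposition \ref{prop:lt}, the family $\cY$ has a classifying map $S \to \Def^{\lt}(Y)$. Its period at $t$ is $[\check\sigma_t] = \iota[\sigma_t] = \psi[\sigma_t]$, because $[\sigma_t]$ is orthogonal to $h$. So the classifying map is the restriction of this isomorphism to $S$. Hence $\check X_t = Y_t$ for $t \in S$, and Corollary \ref{cor:fibers} finishes the proof.
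\end{proof}

\section{When the dual is a global quotient} \label{sec:quotient}

In this section $X$ is a hyper-K\"ahler manifold and $B = \PP^n$, so that $\cB \cong \PP^n \times S$. The group $\pi_1(\cB_0)$ is generated by the conjugates of the meridians around the divisorial components of $\cB \setminus \cB_0$. None of these components contains a fiber of $\cB \to S$. So each dominates $S$ and meets every fiber in a hypersurface. In particular, each meridian is conjugate to a loop in a general fiber. Condition (1) of Theorem \ref{thm:quotient} therefore says that $\cK_0$ is constant.

\begin{proof}[Proof of Theorem \ref{thm:quotient}, the equivalence]
Assume (1), and let $g$ be a section of $\cK_0$. Its graph is dense in a component of the image of $\cW \times_\cZ \cW$ in $\cX \times \cX$, so $g$ is a bimeromorphic self-map of $\cX$. It preserves $\Omega$. Hence it is an isomorphism in codimension one and acts on $H^2(\cX,\ZZ)$. It fixes the general period $[\sigma_t]$, hence all of $h^\perp$. By \eqref{eq:kernel}, it also acts trivially on $H^2(X,\QQ)/h^\perp$. Having finite order, it acts trivially on $H^2(X,\ZZ)$.

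Thus $g$ sends representatives of $\alpha$ to representatives of $\alpha$. These are relatively ample, so $g$ is an automorphism. It follows that $\cZ = \cX/K$. All its divisors are good, all $\check D$ are Cartier on it, and $\check A$ is relatively ample. The construction of Proposition \ref{prop:model} then gives $\cY = \cX/K$. So $\check X = X/K$ and (3) holds.

Assume (3). The finite map $X \to \check X$ preserves the symplectic forms, so it is \'etale over $\check X_\reg$. The preimage of $\check X_\reg$ is simply connected, so the map is Galois. Its $N$ deck transformations give $N$ sections of $K_0$, which is therefore constant. They act trivially on $H^2(X,\ZZ)$ because $b_2(\check X) = b_2(X)$. This proves (2).

Assume (2). By \cite[\S 2 and \S 3.3]{Kim21}, the group $\Aut^\circ(X/B)$ acts on the whole family $\cX \to \cB$, by torsion translations over $\cB_0$. A torsion section that meets $\cK_0$ is contained in it. So $\cK_0$ has $N$ sections, which proves (1).
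\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}, the last assertion]
Let $\Delta$ be the discriminant divisor and $b \in \Delta$ a general point. By \cite{KOS26}, $X_b$ is not a multiple fiber and $\pi^*\cO(1)$ is primitive. Let $\Lambda$ now denote the first homology of a smooth fiber near $X_b$. Since $X_b$ is not multiple, the specialization $\Lambda \to H_1(X_b,\ZZ)$ is surjective. By the assumption on the Betti number, its kernel is $\ZZ v$ for some $v \ne 0$. The monodromy $T$ of any loop in $\cB_0$ near $b$ satisfies
\begin{equation} \label{eq:monodromy}
(T - 1)\Lambda \subset \ZZ v .
\end{equation}

We show that the monodromy translates of $v$ generate $\Lambda$, following \cite[Lem.~4.1]{FWZ26}. Otherwise they are killed by a nonzero homomorphism $\Lambda \to \FF_\ell$, for some prime $\ell$. By \eqref{eq:monodromy}, this homomorphism is invariant under all meridians of $\Delta$. So it defines a nonzero section of $R^1\pi_*\FF_\ell$ over an open set $B_1 \subset B$ whose complement has codimension at least two. Put $X_1 = \pi^{-1}(B_1)$. Its complement also has codimension at least two, as $\pi$ is equidimensional. In the exact sequence
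\[ H^1(X_1,\FF_\ell) \to H^0(B_1,R^1\pi_*\FF_\ell) \to H^2(B_1,\FF_\ell) \to H^2(X_1,\FF_\ell) ,\]
the first group vanishes because $X$ is simply connected. The last map is injective because $\pi^*\cO(1)$ is primitive. This is a contradiction.

Since $\theta$ is primitive and invariant, it follows that $\theta(\Lambda,v) = \ZZ$. A symplectic transformation satisfying \eqref{eq:monodromy} then has the form $x \mapsto x + k\,\theta(x,v)\,v$ with $k \in \ZZ$. So it acts trivially on $\Lambda^\vee/\Lambda$. Every divisorial component of $\cB \setminus \cB_0$ contains $\Delta$, so it has a meridian near $b$. Hence $\cK_0$ is constant.
\end{proof}

\section{Fibrations with a section} \label{sec:section}

We now prove Theorem \ref{thm:section}. The first part applies Theorem \ref{thm:main} twice. The second adapts the $p$-adic argument of Groechenig, Wyss and Ziegler for Hitchin systems \cite{GWZ20}; for its use with stringy invariants, see also \cite{Ito04}. After shrinking $B_0$, the section identifies $X_0$ with $P_0$ and $\check X_0$ with $\check P_0$.

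\begin{proof}[Proof of Theorem \ref{thm:section}, the double dual]
The dual of a projective variety is K\"ahler and Moishezon with rational singularities, so it is projective \cite{Nam02}. Let $d$ be the exponent of $\Lambda^\vee/\Lambda$. The primitive polarization of $\Lambda^\vee$ is $d\theta$, and the corresponding dual lattice is $\frac1d\Lambda$. So the double dual torus fibration is $P_0/P_0[d] \cong P_0$, which is birational to $X$.

Let $Y' \to \check X$ be a $\QQ$-factorial terminalization \cite{BCHM}, and let $X''$ be the dual of $Y' \to B$. Then $X''$ is birational to $X$. Both have trivial canonical class and $X$ is terminal, so every prime divisor of $X''$ appears on $X$. Both are $\QQ$-factorial, so counting exceptional divisors on a common resolution gives $b_2(X'') \le b_2(X)$. By Theorem \ref{thm:main},
\[ b_2(Y') = b_2(X'') \le b_2(X) = b_2(\check X) .\]
Hence $Y' \to \check X$ has no exceptional divisor, and $\check X$ is terminal.
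\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:section}, the stringy $E$-function]
Let $\widetilde X$ be a log resolution of $X$, and write $\divi \sigma^n = \sum e_jE_j$ on it. Let $E_J^\circ$ be the set of points that lie on $E_j$ exactly for $j \in J$. By definition,
\[ E_{\mathrm{st}}(X) = \sum_J E(E_J^\circ;u,v) \prod_{j \in J} \frac{uv-1}{(uv)^{e_j+1}-1} .\]
Spread out these data, the same data for $\check X$, and the isogeny $\lambda$ over a smooth finitely generated $\ZZ[1/N]$-algebra $R \subset \CC$. Lift a homomorphism $R \to \FF_w$ to the ring of Witt vectors of $\FF_w$, and let $k$ be its fraction field. The usual computation on residue discs gives
\begin{equation} \label{eq:volume}
w^{2n}\int_{X_0(k)} |\sigma^n| = \sum_J \#E_J^\circ(\FF_w) \prod_{j \in J} \frac{w-1}{w^{e_j+1}-1} ,
\end{equation}
and likewise for $\check X$.

We compare the two integrals over a point of $B_0(k)$. Let $\lambda : A \to \check A$ be the fiber of the isogeny, with kernel $K$. Since $\lambda^*\check\sigma^n = \sigma^n$, the ratio of the volumes of $\check A(k)$ and $A(k)$ is
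\[ \#\big(\check A(k)/\lambda A(k)\big) \big/ \#K(k) .\]
The isogeny $\lambda$ is self-dual. By Tate's local duality, $\check A(k)/\lambda A(k)$ is its own annihilator in $H^1(k,K)$. Since $N$ is prime to $w$, the local Euler characteristic formula gives $\#H^1(k,K) = (\#K(k))^2$. For both facts see \cite[Ch.~I, \S\S 2--3]{Mil06}. So the ratio is $1$.

By Fubini's theorem, the right-hand sides of \eqref{eq:volume} for $X$ and $\check X$ agree, for every homomorphism $R \to \FF_w$. After clearing denominators, this is an equality of point counts of two $R$-schemes. By Katz's theorem \cite[Appendix]{HRV08}, such schemes have the same $E$-polynomial. Hence $E_{\mathrm{st}}(X) = E_{\mathrm{st}}(\check X)$.
\end{proof}

\section{Example: the Markushevich--Tikhomirov fourfold} \label{sec:example}

This example shows that Theorem \ref{thm:main} cannot be proved by a finite group quotient. Let $T$ be a general del Pezzo surface of degree two, and take the K3 double cover branched along a general curve in $|{-2K_T}|$. A general $C \in |{-K_T}| \cong \PP^2$ has genus one, and its preimage $\widetilde C$ has genus three. Markushevich and Tikhomirov \cite{MT07} compactify the family of Prym varieties of $\widetilde C \to C$ to a projective primitive symplectic orbifold $X \to \PP^2$ with isolated singularities. The fibers have polarization type $(1,2)$.

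The kernel of this polarization is the intersection of the Prym variety with $J(C)$ inside $J(\widetilde C)$, which is $J(C)[2]$. A general pencil in $|{-K_T}|$ has irreducible nodal members. By the Picard--Lefschetz formula, the monodromy around them is a nontrivial transvection of $J(C)[2]$. Thus $K_0$ is not constant, and $X_0 \to \check X_0$ is not a Galois cover.

Theorems \ref{thm:main} and \ref{thm:section} still apply. In this example Menet \cite{Men14} described the dual fibration as a second family of Prym varieties. So Theorem \ref{thm:main} contains both Kim's quotients and, up to birational equivalence, Menet's duals. A link between the two constructions was asked for in the introduction of \cite{Kim21}.

\appendix

\section{Results used from the literature} \label{sec:appendix}

A proper locally trivial family of varieties over a small ball is topologically trivial. It has a simultaneous projective resolution, which is an isomorphism over the smooth locus and whose exceptional divisor has relative simple normal crossings. In particular, the family of smooth loci is also topologically trivial. See \cite[\S 4]{BL22}.

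\begin{theorem}[\cite{BL22}]
Let $X$ be a primitive symplectic variety. Then $H^2(X,\QQ)$ is a pure Hodge structure, and the K\"ahler classes are open in $H^{1,1}(X,\RR)$. There is a nondegenerate rational quadratic form $q_X$ of signature $(3,b_2-3)$ and a constant $c_X > 0$ such that
\[ \int_X x^{2n} = c_X\,\frac{(2n)!}{2^nn!}\,q_X(x)^n .\]
The variety $X$ has a universal locally trivial deformation over a smooth germ $\Def^{\lt}(X)$, with primitive symplectic fibers. The period map is a local isomorphism from $\Def^{\lt}(X)$ to the quadric $\{q_X = 0\} \subset \PP H^2(X,\CC)$.
\end{theorem}

\begin{theorem}[{\cite{Sch20, KL22}; \cite{Mat16}, \cite[Appendix A]{EFGMS25}}] \label{thm:fibration}
Let $\pi : X \to B$ be a Lagrangian fibration of a primitive symplectic variety.
\begin{enumerate}
\item The fibers have dimension $n$, and the general one is a Lagrangian abelian variety contained in $X_\reg$.
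\item Let $S \subset \Def^{\lt}(X)$ be the smooth hypersurface germ where $h$ has type $(1,1)$. The universal family over $S$ factors as $\cX \to \cB \to S$, with $\cB$ flat and projective over $S$. Each $X_t \to B_t$ is a Lagrangian fibration, and the central one is $\pi$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Tak95}] \label{thm:takegoshi}
If $f : M \to Z$ is a surjective morphism from a connected compact K\"ahler manifold to a complex variety, then the sheaves $R^if_*\omega_M$ are torsion-free.
\end{theorem}

The last result is the analytic form of the finite generation theorem of \cite{BCHM}.

\begin{theorem}[\cite{Fuj22}; see also \cite{DHP24}] \label{thm:fg}
Let $(V,\Gamma)$ be a complex analytic klt pair with rational boundary.
\begin{enumerate}
\item If $\rho : V \to U$ is projective and $l(K_V + \Gamma)$ is Cartier with $l > 0$, then $\bigoplus_{k \ge 0} \rho_*\cO(kl(K_V + \Gamma))$ is a locally finitely generated $\cO_U$-algebra.
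\item For every Weil divisor $D$ on $V$, the $\cO_V$-algebra $\bigoplus_{k \ge 0} \cO_V(kD)$ is locally finitely generated.
\end{enumerate}
\end{theorem}

\begin{thebibliography}{EFGMS25}

\bibitem[BL22]{BL22} B.~Bakker and C.~Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Cam21]{Cam21} F.~Campana, \emph{Local projectivity of Lagrangian fibrations on hyperk\"ahler manifolds}, Manuscripta Math. \textbf{164} (2021).

\bibitem[DHP24]{DHP24} O.~Das, C.~Hacon, and M.~P\u{a}un, \emph{On the 4-dimensional minimal model program for K\"ahler varieties}, Adv. Math. \textbf{443} (2024).

\bibitem[EFGMS25]{EFGMS25} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri, and R.~Svaldi, \emph{Boundedness of some fibered K-trivial varieties}, arXiv:2507.00973.

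\bibitem[EM26]{EM26} P.~Engel and L.~Marquand, \emph{Classification of hyperk\"ahler manifolds}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Fis76]{Fis76} G.~Fischer, \emph{Complex analytic geometry}, Lecture Notes in Math., vol.~538, Springer, 1976.

\bibitem[FWZ26]{FWZ26} J.~Fu, S.~Wang, and Z.~Zheng, \emph{Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type}, arXiv:2612.04197.

\bibitem[Fuj22]{Fuj22} O.~Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[GWZ20]{GWZ20} M.~Groechenig, D.~Wyss, and P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020).

\bibitem[HRV08]{HRV08} T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, with an appendix by N.~Katz, Invent. Math. \textbf{174} (2008).

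\bibitem[Ito04]{Ito04} T.~Ito, \emph{Stringy Hodge numbers and $p$-adic Hodge theory}, Compos. Math. \textbf{140} (2004).

\bibitem[KL22]{KL22} L.~Kamenova and C.~Lehn, \emph{Non-hyperbolicity of holomorphic symplectic varieties}, arXiv:2212.11411.

\bibitem[KS21]{KS21} S.~Kebekus and C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Kim21]{Kim21} Y.-J.~Kim, \emph{The dual Lagrangian fibration of known hyper-K\"ahler manifolds}, arXiv:2109.03987.

\bibitem[Kim24]{Kim24} Y.-J.~Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.

\bibitem[KOS26]{KOS26} Y.-J.~Kim, K.~Oguiso, and E.~Shinder, \emph{Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations}, arXiv:2608.10102.

\bibitem[LLX24]{LLX24} Y.~Liu, Z.~Liu, and C.~Xu, \emph{Irreducible symplectic varieties with a large second Betti number}, preprint, 2024.

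\bibitem[MT07]{MT07} D.~Markushevich and A.~S.~Tikhomirov, \emph{New symplectic $V$-manifolds of dimension four via the relative compactified Prymian}, Internat. J. Math. \textbf{18} (2007).

\bibitem[Mat16]{Mat16} D.~Matsushita, \emph{On deformations of Lagrangian fibrations}, K3 surfaces and their moduli, Progr. Math., vol.~315, Birkh\"auser, 2016.

\bibitem[Men14]{Men14} G.~Menet, \emph{Duality for relative Prymians associated to K3 double covers of del Pezzo surfaces of degree 2}, Math. Z. \textbf{277} (2014).

\bibitem[Mil06]{Mil06} J.~S.~Milne, \emph{Arithmetic duality theorems}, second ed., 2006.

\bibitem[Nam02]{Nam02} Y.~Namikawa, \emph{Projectivity criterion of Moishezon spaces and density of projective symplectic varieties}, Internat. J. Math. \textbf{13} (2002).

\bibitem[Sac24]{Sac24} G.~Sacc\`a, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.

\bibitem[Sch20]{Sch20} M.~Schwald, \emph{Fujiki relations and fibrations of irreducible symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020).

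\bibitem[SYZ96]{SYZ} A.~Strominger, S.-T.~Yau, and E.~Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996).

\bibitem[Tak95]{Tak95} K.~Takegoshi, \emph{Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math. Ann. \textbf{303} (1995).

\end{thebibliography}

\end{document}
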